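\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\E}{\mathbb{E}}
\newcommand{\agr}{\operatorname{agr}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Enc}{\operatorname{Enc}}

\title{Lower Bounds for $k$-Submodular Function Minimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the minimization of {\em $k$-submodular functions}, which generalize submodular ($k=1$) and bisubmodular ($k=2$) functions. Both special cases can be solved in polynomial time with a value oracle. Whether this extends to $k\ge3$ was left open by Huber and Kolmogorov in 2012.

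We show that it does not. For every $k\ge 3$, a randomized algorithm for functions of $n$ variables needs $\Omega\big((k/(2\sqrt{k-1}))^n\big)$ queries, even if all marginal values are $\pm1$. The problem stays hard when the function is given by a circuit, unless $\mathrm{NP}\subseteq\mathrm{BPP}$. The proof for circuits adapts the secret families of Doron-Arad, Kulik and Shachnai from matroids to labelings. Two algorithms mark the limits of the lower bound. The first minimizes a $k$-submodular function in time $(2\sqrt{k-1})^n\poly(n,k)$, so the optimal base of the exponent is $\Theta(\sqrt k)$. The second minimizes a submodular function on a power of an arbitrary finite lattice in polynomial time, which answers a question of Krokhin and Larose.
\end{abstract}

\section{Introduction}

A $k$-submodular function assigns a cost to each partial labeling of $n$ elements by $k$ labels. Let $[k]=\{1,\dots,k\}$ and $D_k=\{0\}\cup[k]$, where $0$ stands for ``unlabeled''. Define two commutative operations on $D_k$ by
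\[
a\sqcap a=a\sqcup a=a,\qquad a\sqcap0=0,\qquad a\sqcup0=a,\qquad a\sqcap b=a\sqcup b=0\ \text{ for distinct }a,b\in[k].
\]
They act on $D_k^n$ coordinatewise. A function $f:D_k^n\to\mathbb R$ is {\em $k$-submodular} if
\begin{equation}\label{eq:def}
f(x)+f(y)\ge f(x\sqcap y)+f(x\sqcup y)\qquad\text{for all }x,y\in D_k^n.
\end{equation}

For $k=1$ these are the submodular set functions, whose minimization with a {\em value oracle} is a basic tool of combinatorial optimization \cite{GLS,IFF,Sch}. For $k=2$ they are the bisubmodular functions, which can also be minimized in polynomial time \cite{Qi,FI}. Larger values of $k$ arise in relaxations of multiway cut and other labeling problems, with uses in computer vision \cite{GK} and parameterized algorithms \cite{IWY}.

There were good reasons to expect an efficient algorithm for every $k$. Huber and Kolmogorov \cite{HK} proved a min-max theorem that extends those for $k\le2$. Thapper and \v{Z}ivn\'y \cite{TZ} showed that a linear program minimizes any explicitly given sum of $k$-submodular functions of bounded arity. Yet the oracle problem, posed in \cite{HK}, has to our knowledge remained open for each $k\ge3$. We prove that it has exponential complexity.

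\subsection{Our Results}

Let $|x|$ be the number of nonzero coordinates of $x$, and let $x[e\leftarrow a]$ be $x$ with coordinate $e$ set to $a$. If $x_e=0$, the {\em marginal value} of the label $a$ at $e$ is $\Delta_{e,a}f(x)=f(x[e\leftarrow a])-f(x)$. We call $f$ {\em unit} if $f(\mathbf 0)=0$ and all its marginal values are $\pm1$. Randomized algorithms must succeed with probability at least $\frac23$ on every valid input. Put
\[
\beta_k=\frac{k}{2\sqrt{k-1}},
\]
so that $\beta_2=1$ and $\beta_k>1.06$ for $k\ge3$. Our main result is unconditional.

\begin{theorem}\label{thm:main}
Let $k\ge3$, and let a unit $k$-submodular function $f$ on $D_k^n$ be given by a value oracle.
\begin{enumerate}
\item Every randomized algorithm that decides whether $\min f<0$ makes at least $\beta_k^n/3$ queries in the worst case.
\item For every constant $0\le\delta<1-2/k$, every randomized algorithm that finds $x$ with $f(x)\le\min f+\delta n$ makes $2^{\Omega(n)}$ queries in the worst case.
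\end{enumerate}
\end{theorem}

Unit functions take integer values in $[-n,n]$, so pseudo-polynomial algorithms are excluded as well. The hardness is not caused by the oracle. In {\sc circuit $k$-submodular minimization}, the input is a Boolean circuit $C$ that is promised to compute a $k$-submodular function $f:D_k^n\to\mathbb Z$, and the task is to decide whether $\min f<0$.

\begin{theorem}\label{thm:circuit}
Fix $k\ge3$. Unless $\mathrm{NP}\subseteq\mathrm{BPP}$, {\sc circuit $k$-submodular minimization} has no randomized polynomial-time algorithm. It has no randomized algorithm with running time $2^{o(n)}\poly(|C|)$ unless $3$-SAT on $m$ variables can be solved in randomized time $2^{o(m)}$.
\end{theorem}

Exhaustive search takes $(k+1)^n$ queries, while $\beta_k$ is only about $\sqrt k/2$. The next result shows that the square root is the correct order.

\begin{theorem}\label{thm:alg}
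For $k\ge2$, a $k$-submodular function can be minimized deterministically with $(2\sqrt{k-1})^n\poly(n,k)$ queries and arithmetic operations.
\end{theorem}

The domain $D_k$ lacks an element above all the labels, and our construction depends on this. A function on a lattice is {\em submodular} if $f(x)+f(y)\ge f(x\wedge y)+f(x\vee y)$ for all $x,y$. We show that no finite lattice admits a similar lower bound.

\begin{theorem}\label{thm:lattice}
Given a finite lattice $L$, an integer $B\ge1$, and a value oracle for a submodular function $f:L^n\to\{-B,\dots,B\}$, a minimizer of $f$ can be found deterministically in time $\poly(n,|L|,\log B)$.
\end{theorem}

\begin{table}[htb]
\centering\small
\begin{tabular}{lll}
\toprule
Minimization problem & Previous Results & This Paper\\
\midrule
$k$-submodular, oracle & polynomial for $k\le2$ \cite{GLS,Qi} & $\Theta(\sqrt k)^n$, exponential for $k\ge3$\\
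$k$-submodular, encoded & polynomial for bounded-arity sums \cite{TZ} & hard for circuits, $k\ge3$\\
Submodular on $L^n$, oracle & polynomial for special $L$ \cite{KL,FKMTT} & polynomial for every $L$\\
\bottomrule
\end{tabular}
\caption{Summary of the results. The lower bounds allow randomization.}
\end{table}

\subsection{Technical Contribution}

Our construction resembles the {\em $\Pi$-matroids} of Doron-Arad, Kulik and Shachnai \cite{DKS}. They modify a uniform matroid according to a secret family $\Pi$, whose candidate members are kept apart by a prescribed sum. A linear constraint then forces every solution to be a member of $\Pi$, although almost no query reveals anything about $\Pi$. Taking $\Pi$ to be the solutions of a formula makes the instance succinct. We follow this last step in Theorem~\ref{thm:circuit}.

Our secret is a full labeling $z\in[k]^n$. We modify the free matroid on $[n]\times[k]$ by declaring every $\tau+1$ of the pairs $(e,z_e)$ to be a circuit. If $r$ is the resulting rank function, our objective is $2r(x)-|x|$. On partial labelings, $r$ is the rank function of a multimatroid in the sense of Bouchet \cite{Bou}. Two thresholds now matter. The secret has negative value exactly when $\tau<n/2$. It is hidden when $\tau$ is well above $n/k$, the number of labels that a blind guess gets right. There is room between the thresholds precisely when $k\ge3$. Truncating a function on a hidden random set is a device that also appears in \cite{GHIM,SF}.

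The succinct encoding of \cite{DKS} needs two changes. First, our secret affects exponentially many values, and to evaluate the function we must find every candidate that is close to the query. We therefore replace the prescribed sum by a list-decodable code. Second, \eqref{eq:def} does not tolerate two distant secrets, so we isolate one solution of the formula \cite{VV}.

For Theorem~\ref{thm:alg} we order the elements by their {\em second} smallest marginal value. In this order, some minimizer departs from the greedy label at most $n/2$ times. Counting departures from a default choice is familiar from satisfiability algorithms \cite{PPZ}. For Theorem~\ref{thm:lattice} we construct cutting planes from a chain that plays the role of a Harder--Narasimhan filtration \cite{HN}, without assuming that the lattice is modular.

\subsection{Implications of Our Results and Prior Work}

\paragraph{$k$-Submodular Functions:}
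The closest earlier work is \cite{HK}. Our proof shows that no min-max theorem can give short certificates of optimality in the oracle model: any set of fewer than $\beta_k^n$ values of the function $|x|$ is consistent with a $k$-submodular function that is negative somewhere. Keeping two random labels per element and applying \cite{FI} gives a simple algorithm with running time $(k/2)^n\poly(n)$. Theorem~\ref{thm:alg} has a smaller base for $k\ge15$. Other work on these functions concerns maximization \cite{WZ} and property testing \cite{HP}.

\paragraph{Valued Constraint Satisfaction:}
Together with \cite{TZ}, Theorem~\ref{thm:main} gives a class of functions on a four-element domain that is tractable for explicit sums of bounded arity and intractable with an oracle.

\paragraph{Trees and Semilattices:}
Kolmogorov \cite{Kol} defined submodularity on rooted trees and gave a polynomial algorithm for strongly tree-submodular functions on binary trees. Hirai \cite{Hir} defined submodularity on modular semilattices. Both notions include $k$-submodularity as the case of a star. Hence neither class has a polynomial oracle algorithm in general.

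\paragraph{Finite Lattices:}
Krokhin and Larose \cite{KL} asked which finite lattices allow polynomial oracle minimization, and solved a class that includes the distributive lattices and the pentagon. For {\em diamonds}, obtained by adding a top element to $D_k$, Kuivinen \cite{Kui} gave a pseudo-polynomial algorithm and Fujishige et al.\ \cite{FKMTT} a polynomial one. Theorem~\ref{thm:lattice} covers every finite lattice.

\paragraph{Organization:}
Section~\ref{sec:oracle} defines $\Pi$-functions and proves Theorem~\ref{thm:main}. Section~\ref{sec:circuit} proves Theorem~\ref{thm:circuit}. The two algorithms appear in Section~\ref{sec:upper}, and open questions in Section~\ref{sec:disc}.

\section{The Hardness of Oracle $k$-Submodular Minimization}\label{sec:oracle}

For $x\in D_k^n$ and $z\in[k]^n$, let $\agr(x,z)=|\{e: x_e=z_e\}|$.

\begin{definition}\label{def:pi}
Let $\Pi\subseteq[k]^n$, and let $\tau$ be an integer with $0\le\tau<n/2$. The {\em $\Pi$-function} with threshold $\tau$ is
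\[
f_\Pi(x)=|x|-2\sum_{z\in\Pi}\max\{0,\ \agr(x,z)-\tau\}.
\]
\end{definition}

\begin{lemma}\label{lem:sub}
If $|\Pi|\le1$, then $f_\Pi$ is a unit $k$-submodular function.
\end{lemma}

\begin{proof}
Labeling one more element raises $|x|$ by $1$ and raises the sum by $0$ or $1$. Also $f_\Pi(\mathbf0)=0$, so $f_\Pi$ is unit. Fix $z\in[k]^n$. For $i\in\{0,1\}$, put
\[
u_{i,e}(a)=\mathbf 1[a\ne0]-2i\cdot\mathbf 1[a=z_e],\qquad g_i(x)=2i\tau+\sum_{e}u_{i,e}(x_e).
\]
Then $f_\emptyset=g_0$ and $f_{\{z\}}=\min\{g_0,g_1\}$. We claim that for $i\ge j$ and all $a,b\in D_k$,
\begin{equation}\label{eq:local}
u_{i,e}(a)+u_{j,e}(b)\ge u_{j,e}(a\sqcap b)+u_{i,e}(a\sqcup b).
\end{equation}
There are three cases.
\begin{enumerate}
\item $a=b$ or $b=0$. The two sides are equal.
\item $a=0$. The inequality reads $u_{j,e}(b)\ge u_{i,e}(b)$, which holds since $i\ge j$.
\item $a$ and $b$ are distinct and nonzero. The right side is $0$. Each term on the left is $\pm1$, and at most one is $-1$, since at most one of $a,b$ equals $z_e$.
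\end{enumerate}
Summing \eqref{eq:local} over $e$ gives $g_i(x)+g_j(y)\ge g_j(x\sqcap y)+g_i(x\sqcup y)$. For $i=j=0$ this is \eqref{eq:def} for $f_\emptyset$. For $f_{\{z\}}$, choose $i$ and $j$ that attain the minimum at $x$ and $y$, exchanging $x$ and $y$ if necessary so that $i\ge j$. The right side is then at least $f_{\{z\}}(x\sqcap y)+f_{\{z\}}(x\sqcup y)$.
\end{proof}

\begin{observation}\label{obs:gap}
We have $\min f_\emptyset=0$ and $f_{\{z\}}(z)=2\tau-n<0$. The two functions differ at $x$ only if $\agr(x,z)>\tau$.
\end{observation}

An algorithm must therefore guess more than $\tau$ labels of $z$ before it can notice that $z$ exists.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $z$ be uniform in $[k]^n$.

\begin{claim}\label{clm:hit}
Suppose that $\Pr_z[\agr(x,z)>\tau]\le p$ for every $x\in D_k^n$. If a randomized algorithm decides whether $\min f<0$ for unit $k$-submodular functions with at most $q$ queries, then $qp\ge\frac13$.
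\end{claim}

\begin{proof}
Fix the random bits of the algorithm and run it on $f_\emptyset$. Its queries do not depend on $z$. With probability at least $1-qp$, none of them agrees with $z$ in more than $\tau$ coordinates, and then the run on $f_{\{z\}}$ is the same. Now average over the random bits. The answer on $f_\emptyset$ is ``no'' with probability at least $\frac23$, so the answer on $f_{\{z\}}$ is ``no'' with probability at least $\frac23-qp$. By Lemma~\ref{lem:sub} and Observation~\ref{obs:gap}, the latter probability is at most $\frac13$.
\end{proof}

For the first part, take $\tau=\lceil n/2\rceil-1$. The variable $\agr(x,z)$ is binomial with parameters $|x|\le n$ and $1/k$. By Markov's inequality,
\[
\Pr_z[\agr(x,z)\ge n/2]\le\frac{\E_z\big[(k-1)^{\agr(x,z)}\big]}{(k-1)^{n/2}}\le\frac{(2(k-1)/k)^n}{(k-1)^{n/2}}=\beta_k^{-n}.
\]
Claim~\ref{clm:hit} gives $q\ge\beta_k^n/3$.

For the second part, choose $\gamma$ with $1/k<\gamma<(1-\delta)/2$ and take $\tau=\lfloor\gamma n\rfloor$. Then $\min f_{\{z\}}<-\delta n$, so every point within $\delta n$ of the minimum has negative value. One more query thus distinguishes $f_{\{z\}}$ from $f_\emptyset$, and this is all that the proof of Claim~\ref{clm:hit} uses. By Hoeffding's inequality we may take $p=\exp(-2(\gamma-1/k)^2n)$.
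\end{proof}

\section{Lower Bounds in the Standard Computational Model}\label{sec:circuit}

As in the SAT-matroids of \cite{DKS}, the secret family will consist of the solutions of a formula. We encode these solutions so that $f_\Pi$ is easy to evaluate.

\begin{lemma}\label{lem:code}
For every sufficiently large $m$ there is an injective map $\Enc:\{0,1\}^m\to[3]^n$ with $n=O(m)$ such that the following tasks take deterministic time $\poly(m)$: computing $\Enc(s)$, and listing, for a given $x\in D_k^n$, all $s$ with $\agr(x,\Enc(s))\ge0.45n$.
\end{lemma}

We prove the theorem first and the lemma afterwards.

\begin{proof}[Proof of Theorem~\ref{thm:circuit}]
Let $\phi$ be a $3$-CNF formula on $m$ variables, padded so that $m$ is large. The isolation lemma \cite{VV} adds random affine equations over $\mathbb F_2$ to $\phi$ in polynomial time. The result $\phi'$ has the same variables, and its solutions are solutions of $\phi$. If $\phi$ is satisfiable, then with probability $\Omega(1/m)$ there is exactly one solution of $\phi'$. Set
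\[
\Pi=\{\Enc(s): s\text{ satisfies }\phi'\},\qquad\tau=\lfloor0.45n\rfloor .
\]
Only words $z$ with $\agr(x,z)>0.45n$ contribute to the sum in Definition~\ref{def:pi}. We can list these words by Lemma~\ref{lem:code} and test each against $\phi'$. Hence a circuit for $f_\Pi$ can be built in polynomial time.

Given an algorithm for {\sc circuit $k$-submodular minimization}, reduce its error to $m^{-2}$ by repetition, and stop it whenever it exceeds its time bound. Run it on $O(m)$ independently generated circuits, and accept $\phi$ if some run answers ``yes''. If $\phi$ is unsatisfiable, then $\Pi=\emptyset$ in every run, so all answers are ``no'' with probability $1-O(1/m)$. If $\phi$ is satisfiable, then with probability at least $0.9$ some run has $|\Pi|=1$. In that run the promise holds by Lemma~\ref{lem:sub}, and $\min f_\Pi<0$ by Observation~\ref{obs:gap}. Thus we decide $3$-SAT with bounded error. Since $n=O(m)$, both statements follow.
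\end{proof}

The code is a standard concatenation. We use the following theorem of Guruswami and Sudan \cite{GS}. Given $N$ distinct points of $\mathbb F_Q^2$ and integers $d\ge1$ and $t>\sqrt{dN}$, one can list, in deterministic time $\poly(N,Q)$, all polynomials of degree at most $d$ that pass through at least $t$ of the points.

\begin{proof}[Proof of Lemma~\ref{lem:code}]
Let $\lambda$ be the least integer with $\lambda2^\lambda\ge30000m$. Put $Q=2^\lambda$, $d=\lfloor Q/30000\rfloor$ and $\ell=45000\lambda$.

By Hoeffding's inequality, a word of $[3]^\ell$ agrees in more than $(\frac13+\frac1{300})\ell$ positions with at most an $e^{-\lambda}$ fraction of all words. So we can greedily choose $Q$ {\em inner words} in $[3]^\ell$, any two of which agree in at most $(\frac13+\frac1{300})\ell$ positions. This takes time $3^{O(\ell)}=\poly(m)$. Index the inner words by $\mathbb F_Q$.

We next bound the number $r$ of inner words that agree with a given word of $[3]^\ell$ in at least $0.4\ell$ positions. Represent the three symbols by unit vectors in the plane with pairwise inner product $-\frac12$. Represent a word by the concatenation of its vectors, divided by $\sqrt\ell$. Words that agree in a fraction $\alpha$ of the positions then have inner product $(3\alpha-1)/2$. The sum of the $r$ vectors has norm at least $0.1r$ and squared norm at most $r+0.005r^2$. Hence $r\le200$.

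As $(d+1)\lambda\ge m$, we can view $s$ as a polynomial of degree at most $d$ over $\mathbb F_Q$. Let $\Enc(s)$ consist of $Q$ blocks, where block $a\in\mathbb F_Q$ is the inner word indexed by $s(a)$. The length is $n=Q\ell=O(m)$.

To decode $x$, first replace its symbols outside $[3]$ by $1$, which decreases no agreement with a codeword. Collect all pairs $(a,b)$ such that block $a$ agrees with inner word $b$ in at least $0.4\ell$ positions. There are $N\le200Q$ pairs. If $\agr(x,\Enc(s))\ge0.45n$, then at least $Q/12$ blocks reach agreement $0.4\ell$ with $\Enc(s)$, so $s$ passes through at least $Q/12$ pairs. Since $dN\le Q^2/150<(Q/12)^2$, the algorithm of \cite{GS} lists every such $s$. We then discard the listed polynomials that are not messages or have too little agreement.
\end{proof}

\section{Limits of the Lower Bounds}\label{sec:upper}

\subsection{An Algorithm for $k$-Submodular Functions}

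Write $x\preceq y$ if $x_e\in\{0,y_e\}$ for all $e$. Suppose that $x\preceq y$ and $y_e=0$. Applying \eqref{eq:def} to the pair $x[e\leftarrow a],\,y$ and to the pair $x[e\leftarrow a],\,x[e\leftarrow b]$ gives the familiar inequalities (see \cite{WZ})
\begin{equation}\label{eq:marg}
\Delta_{e,a}f(x)\ge\Delta_{e,a}f(y),\qquad\Delta_{e,a}f(x)+\Delta_{e,b}f(x)\ge0\quad(a\ne b).
\end{equation}
For $x_e=0$, sort the $k$ labels by $\Delta_{e,a}f(x)$, breaking ties by label. Call the first label {\em greedy}, and let $v(x,e)$ be the marginal value of the second. By \eqref{eq:marg}, the number $v(x,e)$ is nonnegative and does not increase as $x$ grows in $\preceq$. The greedy label has marginal value at least $-v(x,e)$, and every other label has marginal value at least $v(x,e)$.

Define a search tree with root $\mathbf0$. At a node $x\notin[k]^n$, choose the first unlabeled element $e$ that maximizes $v(x,e)$. The children of $x$ are the points $x[e\leftarrow a]$ for $a\in[k]$. An edge is a {\em deviation} if its label is not greedy. The values $v(x,e)$ of the chosen elements are non-increasing along every path from the root.

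\begin{lemma}\label{lem:dev}
Let $x^*$ be a minimizer of $f$ with $|x^*|$ as small as possible. Some leaf $y\succeq x^*$ is reached with at most $n/2$ deviations.
\end{lemma}

\begin{proof}
Walk down the tree, giving the chosen element $e$ the label $x^*_e$ if $x^*_e\ne0$ and the greedy label otherwise. The leaf $y$ satisfies $y\succeq x^*$. Let $e_1,\dots,e_s$ be the elements labeled by $x^*$, in the order in which they are met. Let $v_1\ge\dots\ge v_s\ge v_{s+1}:=0$ be their values of $v$ when chosen. Put $\epsilon_i=1$ if the step at $e_i$ is a deviation and $\epsilon_i=-1$ otherwise, and put $S_i=\epsilon_1+\dots+\epsilon_i$.

Let $x^i$ be the restriction of $x^*$ to $e_1,\dots,e_i$. The point $x^{i-1}$ is $\preceq$ the node at which $e_i$ is chosen, so \eqref{eq:marg} gives $f(x^i)-f(x^{i-1})\ge\epsilon_iv_i$. Choose $j\in\{0,\dots,s\}$ that minimizes $S_j$. Summation by parts yields
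\[
f(x^*)-f(x^j)\ge\sum_{i>j}\epsilon_iv_i=\sum_{i>j}(S_i-S_j)(v_i-v_{i+1})\ge0 .
\]
Thus $x^j$ is a minimizer, and the choice of $x^*$ forces $j=s$. Therefore $S_s\le S_0=0$, so there are at most $s/2$ deviations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Enumerate the leaves with at most $n/2$ deviations. Their number is
\[
\sum_{j\le n/2}\binom nj(k-1)^j\le(2\sqrt{k-1})^n .
\]
For each such leaf $y$, the restriction of $f$ to $\{x:x\preceq y\}$ is a submodular set function, which we minimize in strongly polynomial time \cite{IFF,Sch}. By Lemma~\ref{lem:dev}, the best point found is optimal.
\end{proof}

\subsection{An Algorithm for Finite Lattices}

Let $L$ have bottom $\bot$ and top $\top\ne\bot$. Let $P$ be the polytope of tuples $p=(p_1,\dots,p_n)$ of probability distributions on $L$. We identify $L^n$ with the vertices of $P$. A {\em separable} function $h(x)=\sum_eh_e(x_e)$ extends to an affine function on $P$ by taking expectations. Put $H=(2n|L|+1)B$.

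\begin{theorem}\label{thm:cut}
Given a rational $p\in P$, one can compute in polynomial time a point $y\in L^n$ and a separable function $h$ with integer coefficients such that $|h|\le H$, $h\le f$ on $L^n$, and $h(p)\ge f(y)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
In the coordinates $p_e(a)$ with $a\neq\bot$, the polytope $P$ has full dimension $N=n(|L|-1)$ and volume $((|L|-1)!)^{-n}$. Run the central-cut ellipsoid method \cite[Section 3.2]{GLS}. If the center $p$ lies outside $P$, cut with a violated constraint of $P$. Otherwise apply Theorem~\ref{thm:cut}, record $y$, and keep the halfspace $\{q:h(q)\le h(p)\}$. If $h$ is constant, then $y$ is optimal and we stop.

Let $x^*$ be a minimizer and let $K=x^*+\frac1{4H}(P-x^*)$. As long as no recorded point is optimal, we have $h(p)\ge f(x^*)+1$, whereas $h(q)\le f(x^*)+\frac12$ for all $q\in K$. So no point of $K$ is cut off. After $\poly(n,|L|,\log B)$ steps the ellipsoid has smaller volume than $K$. By then a minimizer has been recorded.
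\end{proof}

To prove Theorem~\ref{thm:cut} we first treat one coordinate. Let $X$ be a random element of $L$, and write $[a,b]$ for an interval of $L$. Define the {\em slope} of $a\ne\top$ by
\[
\sigma(a)=1-\min\big\{\E\,\psi(X\vee a):\ \psi\text{ submodular and non-increasing on }[a,\top],\ \psi(a)=1,\ \psi(\top)=0\big\},
\]
and set $\sigma(\top)=0$. This is a linear program of polynomial size. It is feasible because $\psi(y)=\mathbf1[y\ne\top]$ qualifies, and $0\le\sigma(a)\le1$.

\begin{lemma}\label{lem:low}
If $a\le b$ and $\varphi$ is submodular on $[a,b]$, then
\[
\E\,\varphi((X\vee a)\wedge b)\ge(1-\sigma(a))\varphi(a)+\sigma(a)\min\varphi .
\]
\end{lemma}

\begin{proof}
For $y\ge a$, let $\psi(y)=\min\{\varphi(u):a\le u\le y\wedge b\}$. If $u$ and $u'$ are admissible for $y$ and $y'$, then $u\wedge u'$ and $u\vee u'$ are admissible for $y\wedge y'$ and $y\vee y'$. Hence $\psi$ is submodular. It is non-increasing, and it satisfies $\psi(a)=\varphi(a)$, $\psi(\top)=\min\varphi$ and $\psi(y)\le\varphi(y\wedge b)$. If $\psi$ is constant, we are done. Otherwise, normalize $\psi$ and apply the definition of $\sigma(a)$.
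\end{proof}

\begin{lemma}\label{lem:tight}
If $a<b$ and $\sigma(b)<\sigma(a)$, then there is $c$ with $a<c\le b$ such that every submodular $\varphi$ on $[a,c]$ satisfies
\[
\E\,\varphi((X\vee a)\wedge c)\ge(1-\sigma(a))\varphi(a)+\sigma(a)\varphi(c).
\]
\end{lemma}

\begin{proof}
Let $Y=X\vee a$, and let $\psi$ attain the minimum that defines $\sigma(a)$. By submodularity, and by Lemma~\ref{lem:low} on $[a,b]$ and on $[b,\top]$,
\[
1-\sigma(a)=\E\,\psi(Y)\ge\E\,\psi(Y\wedge b)+\E\,\psi(Y\vee b)-\psi(b)\ge1-\sigma(a)+(\sigma(a)-\sigma(b))\psi(b).
\]
So $\psi(b)=0$. Let $c$ be a minimal zero of $\psi$ in $[a,b]$; then $c\ne a$. Since $\psi(Y\vee c)=\psi(c)=0$, submodularity gives $\E\,\psi(Y\wedge c)\le\E\,\psi(Y)=1-\sigma(a)$.

For small $\varepsilon>0$, the function $\psi+\varepsilon\varphi$ attains its minimum over $[a,c]$ at $c$. Applying Lemma~\ref{lem:low} to it gives
\[
1-\sigma(a)+\varepsilon\,\E\,\varphi(Y\wedge c)\ge(1-\sigma(a))(1+\varepsilon\varphi(a))+\sigma(a)\,\varepsilon\varphi(c),
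\]
which is the assertion.
\end{proof}

For $a\ne\top$, let the {\em successor} of $a$ be a minimal element of $\{u>a:\sigma(u)<\sigma(a)\}$ if $\sigma(a)>0$, and let it be $\top$ if $\sigma(a)=0$. The slope of the successor is at most $\sigma(a)$.

\begin{lemma}\label{lem:step}
Let $b$ be the successor of $a$, and let $\theta=\sigma(a)$. Every submodular $\varphi$ on $L$ satisfies
\[
\E[\varphi(X\vee a)-\varphi(X\vee b)]\ge(1-\theta)(\varphi(a)-\varphi(b)).
\]
\end{lemma}

\begin{proof}
For $u\le w$, let $\Gamma(u,w)=\E[\varphi(X\vee u)-\varphi(X\vee w)]-(1-\theta)(\varphi(u)-\varphi(w))$. This quantity is additive along chains, and we must show that $\Gamma(a,b)\ge0$. Submodularity for the pair $X\vee u,\,w$ gives
\begin{equation}\label{eq:gamma}
\Gamma(u,w)\ge\E\,\varphi((X\vee u)\wedge w)-(1-\theta)\varphi(u)-\theta\varphi(w).
\end{equation}
If $\theta=0$, then \eqref{eq:gamma} and Lemma~\ref{lem:low} finish the proof. Assume that $\theta>0$.

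Call $u\in[a,b]$ {\em good} if it minimizes $\varphi$ on $[u,b]$. A minimizer $u_0$ of $\varphi$ on $[a,b]$ is good, and $\Gamma(a,u_0)\ge0$ by \eqref{eq:gamma} and Lemma~\ref{lem:low}. It suffices to find, for each good $u\ne b$, a good $w>u$ with $\Gamma(u,w)\ge0$.

The choice of $b$ gives $\sigma(u)\ge\theta>\sigma(b)$. Apply Lemma~\ref{lem:tight} to $u<b$ to obtain $c$, and let $w$ minimize $\varphi$ on $[c,b]$. Then $w$ is good, $w>u$, and $\varphi(w)\ge\varphi(u)$. On $[u,w]$ define $\bar\varphi(y)=\min\{\varphi(y'):y\le y'\le w\}$. This function is submodular, by the argument in Lemma~\ref{lem:low}. It is non-decreasing and at most $\varphi$, and it satisfies $\bar\varphi(u)=\varphi(u)$ and $\bar\varphi(c)=\varphi(w)$. With $Y=X\vee u$, we get
\[
\E\,\varphi(Y\wedge w)\ge\E\,\bar\varphi(Y\wedge c)\ge(1-\sigma(u))\varphi(u)+\sigma(u)\varphi(w)\ge(1-\theta)\varphi(u)+\theta\varphi(w).
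\]
By \eqref{eq:gamma}, $\Gamma(u,w)\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cut}]
For each coordinate $e$, compute the slopes for $X\sim p_e$, and follow successors from $\bot$ to $\top$. Give a step from $a$ to its successor the value $\sigma(a)$. These values are non-increasing within each coordinate. We can therefore merge all the steps, preserving the order within each coordinate, into one sequence with values $\theta_1\ge\dots\ge\theta_T$, where $T\le n|L|$.

Let step $t$ raise coordinate $e_t$ from $a_t$ to $b_t$. The steps define a chain $y^0<\dots<y^T$ from the bottom of $L^n$ to its top. The function $\varphi_t(u)=f(y^{t-1}[e_t\leftarrow u])$ is submodular on $L$. Define
\[
h(x)=f(y^T)+\sum_{t=1}^T\big(\varphi_t(x_{e_t}\vee a_t)-\varphi_t(x_{e_t}\vee b_t)\big).
\]
It is separable, has integer coefficients, and satisfies $|h|\le H$. Submodularity for the pair $x\vee y^{t-1}$ and $y^{t-1}[e_t\leftarrow x_{e_t}\vee b_t]$ gives
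\[
f(x\vee y^{t-1})-f(x\vee y^t)\ge\varphi_t(x_{e_t}\vee a_t)-\varphi_t(x_{e_t}\vee b_t).
\]
Summing over $t$ yields $f(x)\ge h(x)$. Finally, set $\theta_0=1$ and $\theta_{T+1}=0$. By Lemma~\ref{lem:step},
\[
h(p)\ge f(y^T)+\sum_{t=1}^T(1-\theta_t)\big(f(y^{t-1})-f(y^t)\big)=\sum_{t=0}^T(\theta_t-\theta_{t+1})f(y^t).
\]
The right side is a convex combination of the values $f(y^t)$. We return $h$ and the best point $y^t$.
\end{proof}

\section{Discussion}\label{sec:disc}

We have shown that $k$-submodular minimization is intractable in the oracle model for every $k\ge3$, whereas submodular minimization is tractable on every finite lattice. Our bounds on the base of the exponent, $k/(2\sqrt{k-1})$ and $2\sqrt{k-1}$, differ by a factor of less than $4$. The exact base remains open. For $k=3$ it lies between $3/\sqrt8$ and $3/2$.

Theorem~\ref{thm:circuit} uses a randomized reduction, because our construction holds only one secret. Indeed, if $\Pi=\{z,z'\}$ and $\agr(z,z')\le\tau$, then $f_\Pi$ is negative at $z$ and $z'$ but nonnegative at $z\sqcap z'=z\sqcup z'$. We do not know whether the circuit problem is NP-hard under deterministic reductions.

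It is also open whether the running time in Theorem~\ref{thm:lattice} can be made strongly polynomial. More broadly, it would be interesting to determine which classes that are tractable for explicit sums of bounded arity remain tractable with a value oracle.

\end{document}
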